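\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\sV}{\mathsf V}
\newcommand{\cA}{\mathscr A_2}
\newcommand{\cK}{\mathscr K}
\newcommand{\cN}{\mathscr N}
\newcommand{\cR}{\mathscr R}
\newcommand{\cT}{\mathscr T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Two Weight Cauchy Inequality by Green's Formula]
{A Green's Formula Proof of the Two Weight Inequality
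for the Cauchy Transform from $\R$ to $\C_+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lacey, Sawyer, Shen, Uriarte-Tuero and Wick showed that an $A_2$ condition
and two testing conditions characterize the boundedness of the Cauchy
transform from $L^2(\R;\sigma)$ to $L^2(\overline{\C}_+;\tau)$. We give a
short, self-contained proof of their theorem for arbitrary weights. It
includes the two weight theorem for the Hilbert transform, with common point
masses allowed. The main step uses Green's formula to show that it is enough
to test the transform and its transpose on Cauchy kernels. No random grids,
Haar expansions or stopping times are needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy transform
\[
\sC_\mu f(\zeta)\equiv\int\frac{f(w)}{w-\zeta}\,d\mu(w),
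\]
where $\mu$ is a weight, that is, a locally finite positive Borel measure.
Given weights $\sigma$ on $\R$ and $\tau$ on the closed upper half-plane
$\overline{\C}_+$, one asks when $\sC_\sigma$ maps $L^2(\sigma)$ to
$L^2(\tau)$. Lacey, Sawyer, Shen, Uriarte-Tuero and Wick \cite{LSSUW} found
the answer, motivated by Cohn's problem \cite{Cohn} on Carleson measures for
model spaces. Our purpose is to give a simpler proof of their theorem.

Write $\sC^\epsilon_\mu$ for the transform with integration restricted to
$|w-\zeta|>\epsilon$. The transpose of $\sC^\epsilon_\sigma$ is
$-\sC^\epsilon_\tau$. The two weight inequality is
\begin{equation}\label{e:N}
\|\sC^\epsilon_\sigma f\|_\tau\le\cN\|f\|_\sigma,\qquad\epsilon>0,
\end{equation}
for bounded $f$ of bounded support. Here $\|\cdot\|_\mu$ is the norm of
$L^2(\mu)$. For a bounded interval $I$, let $Q_I\equiv I\times[0,|I|)$.

\begin{theorem}[\cite{LSSUW}]\label{t:main}
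Let $\sigma$ be a weight on $\R$ and $\tau$ a weight on $\overline{\C}_+$.
Then \eqref{e:N} holds for a finite $\cN$ if and only if there are finite
constants $\cA$ and $\cT$ such that, for all intervals $I$,
\begin{equation}\label{e:A2}
\begin{split}
\tau(Q_I)\int_{\R\setminus I}\frac{d\sigma(t)}{(|I|+\dist(t,I))^2}&\le\cA,\\
\sigma(I)\int_{\overline{\C}_+\setminus Q_I}
\frac{d\tau(z)}{(|I|+\dist(z,Q_I))^2}&\le\cA,
\end{split}
\end{equation}
and, for all $I$ and all $\epsilon>0$,
\begin{equation}\label{e:T}
\int_{Q_I}|\sC^\epsilon_\sigma\one_I|^2\,d\tau\le\cT^2\sigma(I),
\qquad
\int_I|\sC^\epsilon_\tau\one_{Q_I}|^2\,d\sigma\le\cT^2\tau(Q_I).
\end{equation}
The best constants satisfy $\cN\simeq\cA^{1/2}+\cT$.
\end{theorem}

In \cite{LSSUW} the theorem is written for the vector Riesz kernel
$(z-t)/|z-t|^2$. This is minus the complex conjugate of our kernel, so the
statements are equivalent. The choice of truncation is immaterial; see
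\S\ref{s:trunc}.

When $\tau$ is carried by $\R$, this is the two weight theorem for the
Hilbert transform. It was conjectured by Nazarov-Treil-Volberg \cite{NTV2}
and proved by Lacey-Sawyer-Shen-Uriarte-Tuero \cite{LSSU} and Lacey
\cite{L}. Hyt\"onen \cite{H} removed the restriction on common point masses.
These proofs, and that of \cite{LSSUW}, combine random dyadic grids, energy
inequalities, corona decompositions, two weight inequalities of Poisson type,
and Lacey's recursion for the stopping form. The extensions to weights on
curves \cite{SSU,LSSW} rest on the same methods. We use none of these tools
or results. On the other hand, our argument depends on the algebra of the
Cauchy kernel, and we make no claim about other kernels.

\subsection{Other Results}

Call the pair $(\sigma,\tau)$ \emph{separated} if both weights are non-zero
and compactly supported, and the support of $\tau$ lies in the open
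half-plane $\C_+$. No truncation is needed for such a pair. For $\lambda$ in
the \emph{lower} half-plane $\C_-$, set
\[
k_\lambda(\zeta)\equiv\frac1{\zeta-\lambda}.
\]
The core of the paper is a reproducing kernel thesis, which to our knowledge
is new.

\begin{theorem}\label{t:kernel}
Let $(\sigma,\tau)$ be separated, and suppose that
\begin{equation}\label{e:K}
\|\sC_\sigma k_\lambda\|_\tau\le\cK\|k_\lambda\|_\sigma,\qquad
\|\sC_\tau k_\lambda\|_\sigma\le\cK\|k_\lambda\|_\tau,\qquad\lambda\in\C_-.
\end{equation}
Then $\|\sC_\sigma f\|_\tau\lesssim\cK\|f\|_\sigma$ for all
$f\in L^2(\sigma)$, with an absolute implied constant.
\end{theorem}

Both directions are tested here. Testing in one direction corresponds to the
reproducing kernel thesis for embeddings of model spaces, which
Nazarov-Volberg \cite{NV} showed to be false.

\subsection{Proof and Organization}

We replace averages over dyadic intervals by averages against
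$|k_\lambda|^2\,d\mu$. The gain is that \eqref{e:K} then bounds the variances
of the two fixed functions $\sC_\sigma1$ and $\sC_\tau1$ at every $\lambda$.
The usual proofs have to compare the transforms of many different indicators,
and this is the source of the energy conditions and the stopping form. Here a
partial fraction identity, \eqref{e:identity} below, takes the place of those
comparisons. Green's formula then splits the bilinear form into two terms,
and Cauchy--Schwarz bounds each one.

Several ingredients come from earlier work. Green's formula was used to
obtain sufficient conditions for the two weight Hilbert inequality by
Nazarov-Treil-Volberg \cite{NTV1} and Nazarov-Volberg \cite{NV}. Closest in
spirit are the proofs of the reproducing kernel thesis, by way of Uchiyama's
lemma, for the Carleson embedding (Petermichl-Treil-Wick \cite{PTW}) and for
Hankel operators (Treil \cite{Treil}). Lemma~\ref{l:embed} is a weighted form
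of Uchiyama's lemma, proved with the Nazarov-Treil-Volberg Bellman function
for the Carleson embedding. For weights on the line, our averages are the
martingales of Doob's $h$-transform. Further credits appear where they are
used.

Section~\ref{s:averages} sets up the averages. Section~\ref{s:necessary}
derives kernel testing from interval testing and records its consequences.
Theorem~\ref{t:kernel} is proved in \S\ref{s:form}. In \S\ref{s:lift} we lift
$\tau$ off the real line and deduce Theorem~\ref{t:main}. Some bounds for
positive kernels, which need only the $A_2$ condition, are postponed to
\S\ref{s:elementary}.

\section{Poisson Averages, Green's Formula}\label{s:averages}

We use the following conventions.
\begin{itemize}
\item We write $\lambda=x-iy$ with $y>0$, and $dA=dx\,dy$. Integrals in $dA$
are over $\C_-$.
\item The operators $\nabla$, $\Delta$ and $\partial=\partial/\partial\lambda$
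act on $\lambda$. The dot product of gradients is bilinear.
\item The height of $\zeta\in\overline{\C}_+$ is $h=\im\zeta$.
\item Constants implied by $\lesssim$ and $\simeq$ are absolute. Those in
$O(\cdot)$ may depend on the data.
\item The \emph{norm of a kernel} is the norm of its integral operator from
$L^2(\sigma)$ to $L^2(\tau)$.
\end{itemize}

With $k=k_\lambda(\zeta)$, put
\[
p\equiv y|k|^2=-\im k-h|k|^2,\qquad q\equiv4h|k|^4 .
\]
Since $\partial k=k^2$ and $(y+h)|k|\le1$, we have
\begin{equation}\label{e:p}
\begin{gathered}
-\Delta p=q,\qquad k^2=-2i\bigl(\partial p+hk|k|^2\bigr),\\
|\nabla p|\le\frac{3p}y,\qquad\int_\R p\,dx=\frac{\pi y}{y+h}.
\end{gathered}
\end{equation}
Thus $p$ is superharmonic in $\lambda$. For real $\zeta$ it is the Poisson
kernel.

Let $\mu$ be a non-zero compactly supported weight on $\overline{\C}_+$. For
bounded $f,g$, define these functions of $\lambda$:
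\[
\sP_\mu f\equiv\int fp\,d\mu,\qquad
\E_\mu f\equiv\frac{\sP_\mu f}{\sP_\mu1},\qquad
\sV_\mu(f,g)\equiv\int(f-\E_\mu f)(g-\E_\mu g)\,p\,d\mu .
\]
Set $\Gamma_\mu(f,g)\equiv-\Delta\sV_\mu(f,g)$, and abbreviate
$\sV_\mu f\equiv\sV_\mu(f,\bar f)$ and $\Gamma_\mu f\equiv\Gamma_\mu(f,\bar f)$.
Note that $\sV_\mu f=\min_{a\in\C}\int|f-a|^2p\,d\mu$.

We will use the product rule in the form
\begin{equation}\label{e:product}
\Delta(N\alpha\beta)=2N\,\nabla\alpha\cdot\nabla\beta
+\alpha\,\Delta(N\beta)+\beta\,\Delta(N\alpha)-\alpha\beta\,\Delta N .
\end{equation}
Apply it to $\sV_\mu(f,g)=\sP_\mu(fg)-\sP_\mu1\cdot\E_\mu f\cdot\E_\mu g$ to
get
\begin{equation}\label{e:Gamma}
\Gamma_\mu(f,g)=2\,\sP_\mu1\;\nabla\E_\mu f\cdot\nabla\E_\mu g
+\int(f-\E_\mu f)(g-\E_\mu g)\,q\,d\mu .
\end{equation}
In particular, $\sV_\mu f$ is superharmonic, and
$|\Gamma_\mu(f,g)|^2\le\Gamma_\mu f\cdot\Gamma_\mu g$.

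Call a smooth function on $\C_-$ \emph{regular} if it and its derivatives of
order at most two are $O((1+x^2)^{-1})$ on each strip $0<a\le y\le b<\infty$.
On such a strip $p$ is comparable to $(1+x^2)^{-1}$ and its derivatives are
$O(p)$, uniformly over the support of $\mu$. Hence $\sP_\mu f$ and
$\sV_\mu(f,g)$ are regular, and multiplication by $\E_\mu f$ preserves
regularity.

\begin{lemma}[Green's Formula]\label{l:green}
Let $\Psi$ be regular, and let $m(y)\equiv\int_\R\Psi\,dx$ be bounded.
\begin{enumerate}
\item If $\Psi\ge0$ is superharmonic, then
$\int(-\Delta\Psi)\,y\,dA\le\sup m$.
\item If $y\Delta\Psi$ is integrable and $m$ has limits at $0$ and $\infty$,
then $\int\Delta\Psi\;y\,dA=m(0+)-m(\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\Psi$ real. Since $m''=\int_\R\Delta\Psi\,dx$, the integral of
$y\Delta\Psi$ over $a<y<b$ equals $[ym'-m]_a^b$. Because $m$ is bounded,
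$ym'(y)\to0$ along some sequence tending to $0$ and along some sequence
tending to $\infty$. Let $a$ and $b$ run through these sequences.
\end{proof}

\begin{lemma}[Embedding]\label{l:embed}
Let $f$ be bounded, and let $M$ be regular and superharmonic with
$0\le M\le\sP_\mu1$. Then
\[
\int\Gamma_\mu f\;y\,dA\le\pi\|f\|_\mu^2,\qquad
\int|\E_\mu f|^2(-\Delta M)\,y\,dA\le4\pi\|f\|_\mu^2 .
\]
\end{lemma}

\begin{proof}
Put $N=\sP_\mu1+M$ and $\alpha=\sP_\mu f/N$. Consider the regular function
\[
W\equiv\sP_\mu|f|^2-N|\alpha|^2=\int|f-\alpha|^2p\,d\mu+|\alpha|^2M .
\]
Then $0\le W\le\sP_\mu|f|^2$, so $\int_\R W\,dx\le\pi\|f\|_\mu^2$. By
\eqref{e:product},
\[
-\Delta W=2N|\nabla\alpha|^2+\int|f-\alpha|^2q\,d\mu+|\alpha|^2(-\Delta M).
\]
All three terms are non-negative, so Lemma~\ref{l:green} gives
$\int(-\Delta W)\,y\,dA\le\pi\|f\|_\mu^2$. The choice $M=0$ proves the first
claim. The second follows from $|\E_\mu f|\le2|\alpha|$.
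\end{proof}

One more square function is needed for the part of a weight that lies above
the line.

\begin{lemma}[Square Function]\label{l:square}
Let $g$ be bounded, let $\gamma=\E_\mu g$, and define
\begin{equation}\label{e:Theta}
\Theta\equiv\sP_\mu1\;|\nabla\gamma|^2
+\frac1y\int|g-\gamma|^2h^2|k|^4\,d\mu .
\end{equation}
Then $\int\Theta\,y\,dA\lesssim\|g\|_\mu^2$.
\end{lemma}

\begin{proof}
The first term is at most $\frac12\Gamma_\mu g$, so Lemma~\ref{l:embed}
controls it. For the second, fix $\zeta$ and $x$, and regard
$\psi=g(\zeta)-\gamma$ and $\omega=h^2|k|^4$ as functions of $y$. We have
$y\omega\le p$ and $|\partial_y\omega|\le4h^2|k|^5\le q$. Integrate by parts,
as in the proof of Hardy's inequality:
\begin{align*}
\int_0^\infty|\psi|^2\omega\,dy
&\le\int_0^\infty\bigl(2|\psi||\nabla\gamma|\,\omega+|\psi|^2q\bigr)\,y\,dy\\
&\le\frac12\int_0^\infty|\psi|^2\omega\,dy
+\int_0^\infty\bigl(2p|\nabla\gamma|^2+|\psi|^2q\bigr)\,y\,dy .
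\end{align*}
The left side is finite, so we can absorb the first term on the right. Now
integrate in $dx\,d\mu(\zeta)$. By \eqref{e:Gamma} and Lemma~\ref{l:embed},
the resulting bound is $2\int\Gamma_\mu g\;y\,dA\le2\pi\|g\|_\mu^2$.
\end{proof}

\section{Necessary Conditions}\label{s:necessary}

\subsection{$A_2$ Condition}

Clearly $\cT\le\cN$. We include the standard argument for the $A_2$
condition.

\begin{proposition}\label{p:A2}
We have $\cA\lesssim\cN^2$.
\end{proposition}

\begin{proof}
Take compact sets $F\subset Q_I$ and $F'\subset\R\setminus I$, and let
$\epsilon<\dist(F,F')$. For fixed $t\in F'$, the numbers $1/(z-t)$ with
$z\in F$ lie in a sector of opening $\pi/2$. Therefore
\[
|\sC^\epsilon_\tau\one_F(t)|\gtrsim\frac{\tau(F)}{|I|+\dist(t,I)} .
\]
Square, integrate over $F'$, and apply the transpose of \eqref{e:N}. Taking
the supremum over $F$ and $F'$ gives the first line of \eqref{e:A2}. For fixed
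$z\notin Q_I$, the numbers $1/(t-z)$ with $t\in I$ also lie in a sector of
opening $\pi/2$. The second line follows in the same way.
\end{proof}

\subsection{Testing on Cauchy Kernels}

Let $D(c,r)$ be the closed disk with center $c$ and radius $r$, and put
$R_I\equiv I\times[0,2|I|)$. For a separated pair we consider the following
symmetric conditions. They are imposed for both $(\mu,\nu)=(\sigma,\tau)$ and
$(\mu,\nu)=(\tau,\sigma)$.
\begin{gather}
\mu(D(c,r))\int\frac{d\nu(\zeta)}{(r+|\zeta-c|)^2}\lesssim\cR^2,
\qquad c\in\R,\ r>0,\label{e:sA}\\
\int_{R_I}|\sC_\mu\one_{R_I}|^2\,d\nu\lesssim\cR^2\mu(R_I),
\qquad I=[a,b).\label{e:sT}
\end{gather}
The next lemma is a form of Muckenhoupt's Hardy inequality \cite{M}. A proof
is in \S\ref{s:elementary}.

\begin{lemma}[Hardy Inequality]\label{l:hardy}
If a separated pair satisfies \eqref{e:sA}, then for every $c\in\R$ the kernel
$(|t-c|+|z-c|)^{-1}$ has norm $\lesssim\cR$.
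\end{lemma}

\begin{proposition}\label{p:kernels}
If a separated pair satisfies \eqref{e:sA} and \eqref{e:sT}, then it satisfies
\eqref{e:K} with $\cK\lesssim\cR$.
\end{proposition}

\begin{proof}
Fix $\lambda=x-iy$. For $n\ge0$, let $R_n$ be the box $R_I$ over
$I=[x-2^ny,x+2^ny)$, and let $R_{-1}=\emptyset$. Take
$\zeta\in R_n\setminus R_{n-1}$ in the support of $\nu$, so that
$|\zeta-\lambda|\simeq2^ny$. Since $k(w)-k(\zeta)=-(w-\zeta)k(w)k(\zeta)$,
\[
\sC_\mu k(\zeta)=k(\zeta)\,\sC_\mu\one_{R_{n+1}}(\zeta)
-\int_{R_{n+1}}k(w)k(\zeta)\,d\mu(w)
+\int_{R_{n+1}^c}\frac{k(w)}{w-\zeta}\,d\mu(w).
\]
Both of the last two integrands are $\lesssim|k(w)|/(|w-x|+|\zeta-x|)$. By
Lemma~\ref{l:hardy}, these two terms together define a function of $\zeta$
with $L^2(\nu)$ norm $\lesssim\cR\|k\|_\mu$. By \eqref{e:sT}, the square of the
norm of the first term is at most a constant times
\[
\cR^2\sum_{n\ge0}(2^ny)^{-2}\mu(R_{n+1})\lesssim\cR^2\|k\|_\mu^2 .\qedhere
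\]
\end{proof}

\subsection{Variance Inequalities}

From here to the end of \S\ref{s:form}, the pair $(\sigma,\tau)$ is separated
and satisfies \eqref{e:K}. Set
\[
u\equiv\sP_\sigma1=y\|k\|_\sigma^2,\qquad
v\equiv\sP_\tau1=y\|k\|_\tau^2,\qquad
S\equiv\sC_\sigma1,\qquad T\equiv\sC_\tau1,
\]
and
\begin{equation}\label{e:Adef}
A(z)=A_\lambda(z)\equiv\int\frac{d\sigma(t)}{(t-z)(t-\bar\lambda)}
=\frac{S(z)-S(\bar\lambda)}{z-\bar\lambda}.
\end{equation}

\begin{lemma}[Variance Inequalities]\label{l:variance}
At every $\lambda\in\C_-$,
\begin{gather}
\sV_\tau S\le\cK^2u,\qquad\sV_\sigma T\le\cK^2v,\label{e:var}\\
uv\le\cK^2,\qquad u\,|\E_\sigma T-T(\lambda)|^2\le\cK^2v,\label{e:uv}\\
\|A\|_\tau+y\|\nabla A\|_\tau\lesssim\cK(u/y)^{1/2}.\label{e:A}
\end{gather}
\end{lemma}

\begin{proof}
By partial fractions, $\sC_\sigma k=(S-S(\lambda))k$ and
$\sC_\tau k=(T-T(\lambda))k$. So \eqref{e:K} says exactly that
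\[
\int|S-S(\lambda)|^2p\,d\tau\le\cK^2u,\qquad
\int|T-T(\lambda)|^2p\,d\sigma\le\cK^2v .
\]
This gives \eqref{e:var} and, by Cauchy--Schwarz, the second half of
\eqref{e:uv}. On $\C_+$ we have $\im S>0$, while $\im S(\lambda)=-u$. Hence
$|S-S(\lambda)|\ge u$ there, and $u^2v\le\cK^2u$.

The function $S$ maps $\C_+$ into itself, and
$\overline{S(\bar\lambda)}=S(\lambda)$. The Schwarz--Pick lemma therefore gives
\[
|A(z)|\le\Bigl|\frac{S(z)-S(\lambda)}{z-\lambda}\Bigr|=|\sC_\sigma k(z)|,
\]
so that $\|A_\lambda\|_\tau\le\cK\|k_\lambda\|_\sigma$. The map
$\lambda\mapsto A_\lambda\in L^2(\tau)$ is antiholomorphic, and
$|k_{\lambda'}|\le2|k_\lambda|$ when $|\lambda'-\lambda|\le y/2$. Cauchy's
estimate on that disk bounds $\nabla A$.
\end{proof}

\section{The Bilinear Form}\label{s:form}

We prove Theorem~\ref{t:kernel}. As $y\to\infty$, the function $iyk_{-iy}$
tends to $1$ uniformly on the support of $\sigma$. So \eqref{e:K} gives
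$\|\sC_\sigma1\|_\tau\le\cK\|1\|_\sigma$, and we may assume that
$\int f\,d\sigma=0$. By density and duality, it suffices to show for bounded
$f$ and $g$ that
\begin{equation}\label{e:goal}
\Bigl|\int fG\,d\sigma\Bigr|\lesssim\cK\|f\|_\sigma\|g\|_\tau,
\qquad G\equiv\sC_\tau g .
\end{equation}
Write $\phi\equiv\E_\sigma f$ and $\gamma\equiv\E_\tau g$.

\subsection{The Main Identity}

Define two functions of $\lambda$ by
\[
e\equiv\int(g-\gamma)\,hA\,p\,d\tau,\qquad
\Phi\equiv G(\lambda)+\gamma\,\bigl(\E_\sigma T-T(\lambda)\bigr)+\frac{2ie}u .
\]
The term $e$ is a correction for the height of $\tau$ above the line.

\begin{lemma}\label{l:identity}
On $\C_-$ we have
\begin{equation}\label{e:identity}
u\Phi=\sP_\sigma G+\sV_\tau(g,S).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda$. For real $t$,
\[
\Bigl(\frac1{z-t}-\frac1{z-\lambda}\Bigr)\frac y{|t-\lambda|^2}
=-\frac{y\,k(z)}{(t-z)(t-\bar\lambda)} .
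\]
Integrate against $(g(z)-\gamma)\,d\tau(z)\,d\sigma(t)$ to obtain
\[
\sP_\sigma G-uG(\lambda)-\gamma u\bigl(\E_\sigma T-T(\lambda)\bigr)
=-\int(g-\gamma)\,ykA\,d\tau .
\]
Now $yk=(\bar z-\bar\lambda)p=(z-\bar\lambda-2ih)p$. By \eqref{e:Adef},
\[
ykA=\bigl(S-S(\bar\lambda)\bigr)p-2ihAp .
\]
Since $\int(g-\gamma)p\,d\tau=0$, the right side of the preceding identity
equals $-\sV_\tau(g,S)+2ie$.
\end{proof}

\subsection{The Gradient Estimate}

\begin{lemma}\label{l:gradient}
We have $\int u|\nabla\Phi|^2\,y\,dA\lesssim\cK^2\|g\|_\tau^2$.
\end{lemma}

\begin{proof}
Let $\Theta$ be as in \eqref{e:Theta}, with $\mu=\tau$. Thus
\begin{equation}\label{e:two}
v|\nabla\gamma|^2\le\Theta,\qquad
\bigl\|(g-\gamma)h|k|^2\bigr\|_\tau\le(y\Theta)^{1/2}.
\end{equation}
As $G$ and $T$ are holomorphic in $\C_-$,
\[
|\nabla\Phi|\lesssim|G'(\lambda)-\gamma T'(\lambda)|
+|\E_\sigma T-T(\lambda)|\,|\nabla\gamma|
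+|\nabla(e/u)|+|\gamma|\,|\nabla\E_\sigma T| .
\]
We claim that each of the first three terms is $\lesssim\cK(\Theta/u)^{1/2}$.

For the first, differentiate $\int(g-\gamma)p\,d\tau=0$ to get
$\int(g-\gamma)\,\partial p\,d\tau=v\,\partial\gamma$. Then \eqref{e:p} and
\eqref{e:two} give
\[
|G'-\gamma T'|=\Bigl|\int(g-\gamma)k^2\,d\tau\Bigr|
\le2v|\nabla\gamma|+2\|k\|_\tau(y\Theta)^{1/2}\le4(v\Theta)^{1/2},
\]
and $v\le\cK^2/u$ by \eqref{e:uv}. For the second term, the claim is immediate
from \eqref{e:uv} and \eqref{e:two}.

For the third, we have
\[
\nabla e=\int(g-\gamma)\,h\,(A\nabla p+p\nabla A)\,d\tau
-\nabla\gamma\int hAp\,d\tau .
\]
Use $p=y|k|^2$, $|\nabla p|\le3|k|^2$ and $h|k|\le1$, followed by \eqref{e:A}
and \eqref{e:two}:
\[
\frac{|e|}y+|\nabla e|
\lesssim\bigl(\|A\|_\tau+y\|\nabla A\|_\tau\bigr)(y\Theta)^{1/2}
+y|\nabla\gamma|\,\|A\|_\tau\|k\|_\tau
\lesssim\cK(u\Theta)^{1/2}.
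\]
Since $|\nabla u|\le3u/y$, the claim follows.

For the fourth term, \eqref{e:Gamma} gives
$2u|\nabla\E_\sigma T|^2=\Gamma_\sigma T$. Altogether,
\[
u|\nabla\Phi|^2\lesssim\cK^2\Theta+|\gamma|^2\,\Gamma_\sigma T .
\]
Apply Lemma~\ref{l:square} to the first summand. Apply Lemma~\ref{l:embed} to
the second, with $\mu=\tau$ and $M=\cK^{-2}\sV_\sigma T$. This choice of $M$ is
allowed by \eqref{e:var}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:kernel}}

We apply Green's formula to the regular function
\[
\Psi\equiv u\phi\Phi=\phi\,\bigl(\sP_\sigma G+\sV_\tau(g,S)\bigr).
\]
The functions $u$, $u\phi$ and $\sP_\sigma G$ are harmonic. So
\eqref{e:product} and \eqref{e:identity} give
\[
\Delta\Psi=2u\,\nabla\phi\cdot\nabla\Phi-\phi\,\Gamma_\tau(g,S).
\]
The last term plays the role of a paraproduct. By Cauchy--Schwarz,
\begin{align*}
\int|\Delta\Psi|\,y\,dA
&\le2\Bigl(\int u|\nabla\phi|^2\,y\,dA\Bigr)^{1/2}
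\Bigl(\int u|\nabla\Phi|^2\,y\,dA\Bigr)^{1/2}\\
&\qquad+\Bigl(\int|\phi|^2\,\Gamma_\tau S\;y\,dA\Bigr)^{1/2}
\Bigl(\int\Gamma_\tau g\;y\,dA\Bigr)^{1/2}
\lesssim\cK\|f\|_\sigma\|g\|_\tau .
\end{align*}
The second of these four integrals is bounded by Lemma~\ref{l:gradient}, and
the others by Lemma~\ref{l:embed}. For the third we take $\mu=\sigma$ and
$M=\cK^{-2}\sV_\tau S$, again using \eqref{e:var}.

It remains to find the limits of $m(y)=\int_\R\Psi\,dx$. We have
$\Psi=O(|\phi|(u+v))$, and $\int_\R(u+v)\,dx$ is bounded. As $y\to\infty$, the
ratio of the values of $p$ at two points of the support of $\sigma$ tends to
$1$ uniformly. Since $\int f\,d\sigma=0$, it follows that $\phi\to0$ uniformly
in $x$. Hence $m$ is bounded and $m(\infty)=0$.

For the limit at $0$, write
\[
\Psi=\sP_\sigma(fG)-\sV_\sigma(f,G)+\phi\,\sV_\tau(g,S).
\]
The first term has $x$-integral $\pi\int fG\,d\sigma$. The second is at most
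\[
2\|f\|_\infty\int|G(t)-G(x)|\,p\,d\sigma(t)
\]
in modulus. Its $x$-integral tends to $0$, because $G$ is bounded and
uniformly continuous on $\R$. The third term is $O(v)$, and
$\int_\R v\,dx=\pi\int y(y+h)^{-1}d\tau\to0$. Thus
$m(0+)=\pi\int fG\,d\sigma$, and Lemma~\ref{l:green} yields \eqref{e:goal}.
\qed

\section{Reduction to Separated Weights}\label{s:lift}

We now prove sufficiency in Theorem~\ref{t:main}. Let $\sigma,\tau$ be
arbitrary weights that satisfy \eqref{e:A2} and \eqref{e:T}, and fix any
$\cR>\cA^{1/2}+\cT$. The plan is to move $\tau$ upward. A common point mass is
moved by its own natural length
\[
\ell(z)\equiv\cR^{-1}\bigl(\sigma\{z\}\,\tau\{z\}\bigr)^{1/2},
\]
which vanishes at all other points. Three positive kernels control the errors:
\[
P_r(t,z)\equiv\frac{r\,\one_{t\ne z}}{r^2+|t-z|^2},\qquad
L(t,z)\equiv\frac{\ell(z)\,\one_{t\ne z}}{|t-z|\,(|t-z|+\ell(z))},\qquad
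E(t,z)\equiv\frac{\one_{t=z}}{\ell(z)} .
\]
We set $E=0$ where $\ell=0$. The part of the diagonal on which $\ell=0$ is
$\sigma\times\tau$-null, and we ignore it. The next lemma is proved in
\S\ref{s:elementary}.

\begin{lemma}\label{l:positive}
The kernels $P_r$, $r>0$, have norm $\lesssim\cA^{1/2}$. The kernels $L$ and
$E$ have norm $\lesssim\cR$. Moreover, $\ell(a)\ell(b)\le|a-b|^2$ for
$a\ne b$.
\end{lemma}

Fix $\epsilon>0$ and an interval $I_0=[-n,n)$. Define
\[
\eta(z)\equiv\max\{\epsilon,\ell(z)\},\qquad\hat z\equiv z+i\eta(z).
\]
Let $\hat\sigma=\one_{I_0}\sigma$, and let $\hat\tau$ be the image of
$\one_{Q_{I_0}}\tau$ under $z\mapsto\hat z$. We may assume that both are
non-zero. The pair $(\hat\sigma,\hat\tau)$ is then separated.

For real $t$ we have $|t-\hat z|^2\ge|t-z|^2+\eta(z)^2$. It follows that
\begin{equation}\label{e:compare}
\Bigl|\frac1{t-\hat z}-\frac{\one_{|t-z|>\epsilon}}{t-z}\Bigr|
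\le2P_\epsilon+2L+E .
\end{equation}
Indeed, if $|t-z|>\epsilon$, the left side equals
$\eta(z)/(|t-z||t-\hat z|)$. This is at most $2P_\epsilon$ when
$\eta(z)=\epsilon$, and at most $2L$ when $\eta(z)=\ell(z)$. If
$0<|t-z|\le\epsilon$, the left side is at most $1/\epsilon\le2P_\epsilon$. If
$t=z$, it is at most $E$.

\begin{lemma}[Lifting]\label{l:lift}
The pair $(\hat\sigma,\hat\tau)$ satisfies \eqref{e:sA} and \eqref{e:sT}.
\end{lemma}

\begin{proof}[Proof of \eqref{e:sA}]
Let $I=[c-2r,c+2r)$. Recall that $|\hat z-c|\ge\max\{|z-c|,\ell(z)\}$. In
particular, if $\hat z\in D(c,r)$, then $z\in Q_I$ and $\ell(z)\le r$. The
contributions to the two integrals in \eqref{e:sA} from $t\notin I$ and from
$z\notin Q_I$ are therefore controlled by \eqref{e:A2}. In both cases, what
remains is at most a constant times
\[
\sigma(I)\int_{Q_I}\frac{d\tau(z)}{(r+\ell(z))^2}.
\]
This is the square of the norm of the rank one kernel
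$\one_I(t)\one_{Q_I}(z)/(r+\ell(z))$. That kernel is $\lesssim P_r+E$, so
Lemma~\ref{l:positive} completes the estimate.
\end{proof}

\begin{proof}[Proof of \eqref{e:sT}]
If $|I|<\epsilon$, then $|t-\hat z|^{-1}\le|I|^{-1}$, and it suffices to note
that $\hat\sigma(I)\hat\tau(R_I)\lesssim\cR^2|I|^2$ by \eqref{e:sA}. So let
$|I|\ge\epsilon$, and put
\[
J\equiv I\cap I_0,\qquad U\equiv\{z\in Q_{I_0}:\hat z\in R_I\}.
\]
Then $\hat\sigma(R_I)=\sigma(J)$ and $\hat\tau(R_I)=\tau(U)$. We must test the
kernel $(t-\hat z)^{-1}$ on $J\times U$, against the function $1$, in both
directions.

By the last claim of Lemma~\ref{l:positive}, at most one point of $I$ has
$\ell>|I|$. Choose $a\in I$ so that $\eta\le|I|$ on $Q_I\setminus\{a\}$. Let
$J_-$ and $J_+$ be the parts of $J$ strictly to the left and right of $a$;
discard either one if it is empty. By the choice of $a$, we have
$Q_{J_\pm}\subset U$. Each $(t,z)\in J\times U$ falls into one of three cases.
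\begin{enumerate}
\item The points $t$ and $\re z$ do not lie in the same interval $J_\pm$. Then
$a$ lies between them, and $|t-a|+|\hat z-a|\le2|t-\hat z|$.
\item Both lie in the same $J_\pm$, and $\im z\ge|J_\pm|$. With $c$ the center
of that interval, $|t-c|+|\hat z-c|\le3|t-\hat z|$.
\item We have $(t,z)\in J_\pm\times Q_{J_\pm}$. Here we use \eqref{e:compare}.
\end{enumerate}
In the first two cases, Lemma~\ref{l:hardy} applies to the pair
$(\hat\sigma,\hat\tau)$. Hence, on $J\times U$, the kernel $(t-\hat z)^{-1}$
differs from
\[
\sum_\pm\one_{J_\pm}(t)\,\one_{Q_{J_\pm}}(z)\,
\frac{\one_{|t-z|>\epsilon}}{t-z}
\]
by a kernel of norm $\lesssim\cR$. For the displayed kernel, both testing
inequalities follow from \eqref{e:T} for $J_\pm$, since
$\sigma(J_\pm)\le\sigma(J)$ and $\tau(Q_{J_\pm})\le\tau(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Necessity was shown in \S\ref{s:necessary}. For sufficiency,
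Lemma~\ref{l:lift}, Proposition~\ref{p:kernels} and Theorem~\ref{t:kernel}
show that $\sC_{\hat\sigma}:L^2(\hat\sigma)\to L^2(\hat\tau)$ has norm
$\lesssim\cR$. By \eqref{e:compare} and Lemma~\ref{l:positive},
\[
\|\one_{Q_{I_0}}\sC^\epsilon_\sigma(f\one_{I_0})\|_\tau
\lesssim\cR\|f\|_\sigma,
\]
uniformly in $\epsilon$ and $I_0$. Let $I_0$ increase to $\R$, and then let
$\cR$ decrease to $\cA^{1/2}+\cT$.
\end{proof}

\section{Elementary Estimates}\label{s:elementary}

\subsection{Proof of Lemma~\ref{l:hardy}}

Put $\rho=|\cdot-c|$, and split the kernel according to which of $\rho(t)$ and
$\rho(z)$ is larger. The larger one is positive, since the pair is separated.
By symmetry, it suffices to bound
\[
\mathsf Hf(\zeta)\equiv\frac{\one_{\rho(\zeta)>0}}{\rho(\zeta)}
\int_{\{\rho\le\rho(\zeta)\}}f\,d\mu,\qquad f\ge0,
\]
from $L^2(\mu)$ to $L^2(\nu)$. By \eqref{e:sA},
\[
\mu\{\rho\le r\}\int_{\{\rho\ge r,\ \rho>0\}}\rho^{-2}\,d\nu\lesssim\cR^2
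\]
for $r>0$, and by monotone convergence also for $r=0$. Expanding the square
gives
\[
\|\mathsf Hf\|_\nu^2\lesssim\cR^2\int f(w)\,
\Bigl(\frac1{\mu\{\rho\le\rho(w)\}}\int_{\{\rho\le\rho(w)\}}f\,d\mu\Bigr)\,
d\mu(w).
\]
The average is dominated by the maximal function over the nested sets
$\{\rho\le r\}$. That operator has weak $(1,1)$ constant one, and so is
bounded on $L^2(\mu)$ by an absolute constant. \qed

\subsection{Proof of Lemma~\ref{l:positive}}

The bound for $P_r$ is the usual single scale estimate; compare
\cite[\S2]{H}. Given $s>0$, partition $\R$ into half-open intervals $J$ of
length $s/2$. If $t\in J$ and $s\le|t-z|<2s$, then $z$ lies in
\[
F_J\equiv\{z\in\overline{\C}_+\setminus Q_J:\dist(z,J)<2s\}.
\]
These sets have bounded overlap, and $\sigma(J)\tau(F_J)\lesssim\cA s^2$ by
\eqref{e:A2}. By Cauchy--Schwarz, the kernel $\one_{s\le|t-z|<2s}$ has norm
$\lesssim\cA^{1/2}s$. Sum over $s=2^j$, using
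$\sum_{j\in\mathbb Z}r2^j/(r^2+4^j)\lesssim1$.

For a common point mass $a$, write $\sigma_a=\sigma\{a\}$ and
$\tau_a=\tau\{a\}$. The kernel $E$ is diagonal, with normalized entries
$(\sigma_a\tau_a)^{1/2}/\ell(a)=\cR$. Next, take $I=[a,a+\delta)$ in
\eqref{e:A2} and let $\delta\to0$. Fatou's lemma gives
\begin{equation}\label{e:atom}
\tau_a\int_{t\ne a}\frac{d\sigma(t)}{|t-a|^2}\le\cR^2 .
\end{equation}
Thus $\tau_a\sigma_b\le\cR^2|a-b|^2$ for distinct common point masses $a,b$.
Multiplying by the same inequality with $a,b$ exchanged, we get
$\ell(a)\ell(b)\le|a-b|^2$.

We bound $L$ by the Vinogradov--Senichkin argument; see \cite{Nik}. The
function $L_a=L(\cdot,a)$ is at most $|t-a|^{-1}$ and at most
$\ell(a)|t-a|^{-2}$. So \eqref{e:atom} gives
\[
\tau_a\|L_a\|_\sigma^2\le\cR^2,\qquad
\int L_a\,d\sigma\le\cR\,(\sigma_a/\tau_a)^{1/2}.
\]
Let $a\ne b$. Every $t$ is at distance at least $|a-b|/2$ from $a$ or from
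$b$. Accordingly, $L_a(t)\le4L_a(b)$ or $L_b(t)\le4L_b(a)$. Therefore
\[
(\tau_a\tau_b)^{1/2}\int L_aL_b\,d\sigma\le4\cR\,(B_{ab}+B_{ba}),
\qquad B_{ab}\equiv\tau_a^{1/2}L_a(b)\,\sigma_b^{1/2}.
\]
Let $X$ be a finite set of common point masses, and let $N<\infty$ be the norm
of $L$ restricted to $z\in X$. Then $N^2$ is the norm of the Gram matrix of
the functions $\tau_a^{1/2}L_a$, $a\in X$. The matrix $(B_{ab})_{a,b\in X}$ is
a compression of the restricted operator, so its norm is at most $N$. All
entries are non-negative, and we conclude that $N^2\le\cR^2+8\cR N$. Hence
$N\le9\cR$, for every $X$. \qed

\subsection{Truncations}\label{s:trunc}

We close by checking that Theorem~\ref{t:main} covers the other usual readings
of the singular integral. Proposition~\ref{p:A2} applies to all of them,
because its proof uses only sets at a positive distance. So assume
\eqref{e:A2}, and let $K^\epsilon$ be the kernel of $\sC^\epsilon_\sigma$.

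The standard truncations $K_{\alpha,\beta}$ of \cite{LSSUW} agree with the
full kernel for $\alpha<|t-z|<\beta$, vanish unless
$\alpha/2\le|t-z|\le2\beta$, and are $\lesssim|t-z|^{-1}$. Thus
\[
|K_{\alpha,\beta}-K^\alpha+K^\beta|\lesssim P_\alpha+P_\beta .
\]
On a given bounded set, $|K_{\alpha,\beta}-K^\alpha|\lesssim P_\alpha$ once
$\beta$ is large. By Lemma~\ref{l:positive}, the quantities $\cN+\cA^{1/2}$
and $\cT+\cA^{1/2}$ change only by bounded factors when these truncations are
used.

Finally, suppose that testing is assumed for an untruncated transform. That
is, let $\mathsf B$ be a bilinear form on bounded functions of bounded support
which is given by the Cauchy kernel when the supports are at a positive
distance, and which satisfies
\[
|\mathsf B(\one_I,g\one_{Q_I})|\le\cT_0\,\sigma(I)^{1/2}\|g\|_\tau,\qquad
|\mathsf B(f\one_I,\one_{Q_I})|\le\cT_0\,\|f\|_\sigma\,\tau(Q_I)^{1/2}.
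\]
We claim that \eqref{e:T} holds with $\cT\lesssim\cT_0+\cA^{1/2}$. If
$|I|\le\epsilon$, then $|K^\epsilon|\lesssim P_\epsilon$ on $I\times Q_I$.
Otherwise, cut $I$ into intervals $J$ of equal length between $\epsilon/2$ and
$\epsilon$. Let $J^*$ be the union of $J$ and its neighbors in $I$. For $f$
supported on $I$ and $g$ supported on $Q_I$, the differences
\[
\mathsf B(\one_I,g)-\sum_J\mathsf B(\one_{J^*},g\one_{Q_J}),\qquad
\mathsf B(f,\one_{Q_I})-\sum_J\mathsf B(f\one_J,\one_{Q_{J^*}})
\]
are given by kernels that differ from $K^\epsilon$ on $I\times Q_I$ by at most
a constant times $P_\epsilon$. The two sums are controlled by testing on the
intervals $J^*$, which have bounded overlap. This proves the claim. Hence
\eqref{e:N} holds, and the bound passes to any pointwise or weak limit of the
truncations.

\end{document}
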